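\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remintro}[thmintro]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ball}{\mathbb B}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\T}{\mathcal T}
\newcommand{\Sl}{\mathcal S}
\newcommand{\dist}{\mathrm d}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
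\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\re}{\operatorname{Re}}

\title[Uniform Dehn fillings and K\"ahler groups]{Uniform Dehn fillings, and applications to hyperbolic K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth complex projective surface whose fundamental group is Gromov hyperbolic and whose universal cover is not holomorphically convex. Thus the Shafarevich conjecture fails even for hyperbolic groups. The same construction gives projective surfaces whose fundamental group is hyperbolic relative to any prescribed finitely presented group. We deduce that every superadditive Dehn function is the Dehn function of a K\"ahler group, which answers a question of Llosa Isenrich and Tessera for such functions and identifies the isoperimetric spectrum of K\"ahler groups with that of all finitely presented groups. Our groups are obtained by killing torsion in finite-index subgroups of Dehn filling quotients associated to the five-punctured sphere.
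\end{abstract}

\maketitle

\section*{Introduction}

Quotients of mapping class groups by powers of Dehn twists are fundamental groups of projective orbifolds, and so they are a natural source of K\"ahler groups \cite{BK,EF}. For the five-punctured sphere these quotients are hyperbolic, but the hyperbolicity constants of their Cayley graphs diverge as the powers grow. Mangioni and Sisto \cite{MS} showed that the quotients nevertheless act on spaces whose constants do not depend on the filling, and they used this uniformity to locate all torsion elements. Here we apply their idea in the opposite direction. Since the constants can be fixed before the filling is chosen, we can design a filling in which a given configuration of torsion elements is far from its translates. Killing these elements changes the group in a controlled way, and the result is still the fundamental group of a projective surface.

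Our first application concerns the Shafarevich conjecture, which predicted that the universal cover of a smooth projective variety is \emph{holomorphically convex}, meaning that every sequence without accumulation points is unbounded for some holomorphic function. This holds when the fundamental group is linear over $\C$, by a theorem of Eyssidieux, Katzarkov, Pantev, and Ramachandran \cite{EKPR}. The general conjecture was recently disproved by OpenAI, first with a surface \cite{OA1} and then with a fourfold whose fundamental group is large \cite{OA2}. As far as we know, the case of hyperbolic groups remained open. We settle it, independently of these examples.

\begin{thmintro}\label{thm:A}
There is a smooth complex projective surface $Y$ such that $\pi_1(Y)$ is Gromov hyperbolic and the universal cover of $Y$ is not holomorphically convex.
\end{thmintro}

\noindent The obstruction is an infinite connected union of compact curves, permuted by a free product of two finite groups. Bogomolov and Katzarkov \cite{BK} proposed to look for such configurations by killing small powers of some vanishing cycles of a fibration and large powers of all the others. The difficulty in their programme is to prove that the free product survives, and this is where uniformity enters.

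The second application is to isoperimetric inequalities. Llosa Isenrich and Tessera asked which functions are Dehn functions of K\"ahler groups \cite[Question 1]{LIT}. They observed that linear, quadratic, and exponential functions occur, and gave one further example, whose Dehn function lies between $n^3$ and $n^6$. Write $\delta_B$ for the Dehn function of a group $B$, up to the usual equivalence, and write $\overline f(n)=\max\{\sum f(n_i)\mid \sum n_i=n\}$ for the superadditive closure of a function $f$.

\begin{thmintro}\label{thm:B}
For every finitely presented group $B$ there is a smooth complex projective surface whose fundamental group has Dehn function $\overline{\delta_B}$. In particular, a superadditive function is the Dehn function of a K\"ahler group if and only if it is the Dehn function of a finitely presented group.
\end{thmintro}

\noindent Hence the exponents $\alpha$ for which $n^\alpha$ is a Dehn function are the same for K\"ahler groups as for all finitely presented groups. They are dense in $[2,\infty)$ by \cite{BB}, and include every rational $\alpha\ge2$ by \cite{BBFS}. Theorem~\ref{thm:B} follows from a more precise statement.

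\begin{thmintro}\label{thm:C}
For every finitely presented group $B$ there is a smooth complex projective surface whose fundamental group is hyperbolic relative to a subgroup isomorphic to $B$.
\end{thmintro}

\begin{corintro}\label{cor:D}
Every hyperbolic group is an almost malnormal quasiconvex subgroup of a hyperbolic K\"ahler group.
\end{corintro}

\subsection*{Outline and strategies}
Section~\ref{sec:background} collects the results that we quote. In Section~\ref{sec:uniform} we define Dehn fillings $G_\nu$ in which the order of a Dehn twist may depend on the curve, and we show that each of them acts geometrically on a CAT$(-1)$ complex surface. Each $G_\nu$ has a normal \emph{fibre subgroup}, coming from the Birman exact sequence.

The main technical result is Theorem~\ref{thm:main}, proved in Section~\ref{sec:killing}. It starts from a subgroup $H$ of the fibre which is undistorted uniformly over the fillings, and from a normal subgroup $L\unlhd H$ generated by torsion. Roughly, it says that $H/L$ is a peripheral subgroup of a projective group. We first choose the orders of the twists one at a time, using Wise's malnormal special quotient theorem, so that $H$ has a very wide collar in a finite-index subgroup of $G_\nu$. A wide collar allows one to kill even short elements of $H$, in the spirit of Gromov and Thurston \cite{GT}. The required width depends on the constants of the action, while the filling depends on the width, so the argument would be circular without uniformity.

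The last two sections provide the subgroups $H$. In Section~\ref{sec:shaf} we take a free product of two Fuchsian groups of genus zero and prove Theorem~\ref{thm:A}. In Section~\ref{sec:peripheral} we find a right-angled Fuchsian building whose automorphism group virtually meets the fibre in a lattice. Suitable subgroups of this lattice yield Theorems~\ref{thm:B} and~\ref{thm:C}. That arbitrary groups can be obtained by killing torsion in subgroups of a lattice is an idea of Panov and Petrunin \cite{PP}.

\begin{remintro}[Superadditivity]
Guba and Sapir conjectured that every Dehn function is equivalent to a superadditive one \cite{GS}. If so, Theorem~\ref{thm:B} answers \cite[Question 1]{LIT} for all functions. We do not prove their conjecture, and our method says nothing about possible exceptions to it.
\end{remintro}

\section{Background}\label{sec:background}

\subsection{The five-punctured sphere}
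\begin{notation}
Let $\M=\{(\lambda,z)\in(\C-\{0,1\})^2\mid z\ne\lambda\}$ be the moduli space of five ordered points $0,1,\infty,\lambda,z$ on the sphere, and let $\T$ be its universal cover. The group $G=\pi_1(\M)$ is the pure mapping class group of the five-punctured sphere $S_5$. Let $\Mb$ be the blowup of $\mathbb P^1\times\mathbb P^1$ at $(0,0)$, $(1,1)$, and $(\infty,\infty)$. The boundary $\Mb-\M$ consists of ten rational curves with normal crossings, which we call \emph{lines}. Their meridians are the Dehn twists $T_\gamma$, and the two meridians at a crossing are twists around disjoint curves.

The projection to $\lambda$ gives the Birman exact sequence
\[1\to F\to G\xrightarrow{\ p\ }\Lambda\to1,\qquad F=\langle x_1,x_2,x_3,x_4\mid x_1x_2x_3x_4\rangle=\pi_1(S_4),\]
where $\Lambda=\pi_1(\C-\{0,1\})$ is the pure mapping class group of $S_4$. A \emph{slope} is an isotopy class of essential simple closed curves on $S_4$. A slope $s$ determines a Dehn twist $\tau_s\in\Lambda$ and, up to conjugacy and inversion, an element $c_s\in F$. All the $x_i$ and $c_s$ have order five in $H_1(F;\Z/5)$.
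\end{notation}

\noindent We use the following description of curves on $S_5$, see \cite[Section 4.2]{FM} and \cite{KLS}. A curve is \emph{horizontal} if it becomes peripheral when $z$ is forgotten. Up to inversion, the twists around horizontal curves are the conjugates of the $x_i$ in $F$. Every other curve $\gamma$ projects to a slope $s$, and $p(T_\gamma)=\tau_s$. The curves of slope $s$, with edges given by disjointness, form the Bass--Serre tree of the splitting of $F$ over $\langle c_s\rangle$. The stabiliser in $F$ of an edge $\{\gamma,\gamma'\}$ is generated by $T_\gamma T_{\gamma'}^{-1}$.

\begin{lem}\label{lem:twists}
If $\gamma,\gamma'$ have slope $s$, then $T_\gamma^kT_{\gamma'}^{-k}$ lies in the normal closure $\ncl{c_s^k}$ of $c_s^k$ in $F$. In particular, $T_\gamma^k$ acts trivially on $F/\ncl{c_s^k}$.
\end{lem}
\begin{proof}
If the curves are disjoint then $T_\gamma^kT_{\gamma'}^{-k}=(T_\gamma T_{\gamma'}^{-1})^k$. In general, multiply these elements along a path in the tree. The last statement follows from $T_\gamma^kfT_\gamma^{-k}f^{-1}=T_\gamma^kT_{f\gamma}^{-k}$.
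\end{proof}

\noindent Let $\Ball\subset\C^2$ be the unit ball, with its complex hyperbolic metric of curvature between $-4$ and $-1$, and let $DT_5\unlhd G$ be generated by the fifth powers of all Dehn twists.

\begin{thm}[{\cite{Hir}, \cite{DM} with all weights equal to $2/5$}]\label{thm:ball}
The orbifold obtained from $\Mb$ by assigning order five to each line is the quotient of $\Ball$ by the cocompact lattice $G/DT_5$. The preimage of the boundary is a locally finite union of complex geodesics, called \emph{mirrors}, any two of which are disjoint or orthogonal.
\end{thm}

\noindent We give $\Mb$ the quotient metric, and all covers of $\M$ the pulled-back path metric.

\subsection{Virtually special groups}
By \emph{virtually special} we always mean virtually compact special. Quasiconvex subgroups of a hyperbolic, virtually special group are separable \cite{HW}. An amalgam of two cocompact Fuchsian groups over a finite group is hyperbolic and virtually special, being virtually a free product of surface groups and a free group.

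\begin{lem}\label{lem:msqt}
Let $Q$ be hyperbolic and virtually special, let $g_1,\dots,g_j\in Q$, and let $\Phi\subset Q$ be finite. For all sufficiently divisible $k>0$, the group $Q/\ncl{g_1^k,\dots,g_j^k}$ is hyperbolic and virtually special, and $\Phi$ injects into it.
\end{lem}
\begin{proof}
We may discard the $g_i$ of finite order. The maximal virtually cyclic subgroups containing the others, taken up to conjugacy, form an almost malnormal quasiconvex collection. The quotient is a Dehn filling of this collection along finite-index normal subgroups, which are arbitrarily deep when $k$ is sufficiently divisible. Apply the malnormal special quotient theorem (\cite{Wise}, in the form of \cite[Corollary 2.8]{AGM}) and the Dehn filling theorem \cite[Theorem 1.1]{Osin07}.
\end{proof}

\subsection{Rotating families}
Let $\Gamma$ act on a $\delta$-hyperbolic geodesic space, where $\delta>0$. A \emph{rotating family} is an invariant set of \emph{apices} $c$, together with subgroups $\Gamma_c$ fixing $c$ such that $\Gamma_{gc}=g\Gamma_cg^{-1}$. It is \emph{very rotating} if, whenever $g\in\Gamma_c-\{1\}$, $\dist(x,c),\dist(y,c)\in[20\delta,40\delta]$, and $\dist(gx,y)\le15\delta$, every geodesic from $x$ to $y$ contains $c$.

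\begin{thm}[{\cite[Theorem 5.3 and Proposition 5.28]{DGO}}]\label{thm:DGO}
There is a universal constant $\varkappa\ge200$ with the following property. Suppose that the apices of a very rotating family are pairwise at distance at least $\varkappa\delta$, and let $N$ be generated by all the $\Gamma_c$. Then every element of $N$ is loxodromic or lies in some $\Gamma_c$, and the quotient of the space by $N$ is $\varkappa\delta$-hyperbolic.
\end{thm}

\section{Uniform spaces for Dehn fillings}\label{sec:uniform}

\subsection{The fillings and their spaces}
We let the order of a twist depend on its slope, at the cost of passing to a finite-index subgroup of $G$.

\begin{defn}
A \emph{weight} is a function $\nu$ from the set of slopes to the positive multiples of $5$, together with a finite-index subgroup $M\le\Lambda$, such that $\nu$ is $M$-invariant and $\tau_s^{\nu(s)}\in M$ for all $s$. Set $\nu(\gamma)=\nu(s)$ if $\gamma$ has slope $s$, and $\nu(\gamma)=5$ if $\gamma$ is horizontal. Let
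\[K_\nu=\langle T_\gamma^{\nu(\gamma)}\rangle_\gamma\unlhd p^{-1}(M),\qquad G_\nu=p^{-1}(M)/K_\nu,\]
and let $F_\nu\unlhd G_\nu$ be the image of $F$. Finally, let $X_\nu$ be the metric completion of $\T/K_\nu$. We fix a point $o\in\T$ once and for all, and also write $o$ for its image in $X_\nu$.
\end{defn}

\noindent Since $K_\nu\le DT_5$, there is a length-preserving map $\beta\colon X_\nu\to\Ball$.

\begin{prop}\label{prop:space}
The following hold for every weight $\nu$.
\begin{enumerate}[label=(\roman*)]
\item $X_\nu$ is a complex surface and a proper CAT$(-1)$ space. The group $G_\nu$ acts on it properly and cocompactly by holomorphic isometries, freely on $\T/K_\nu$, and with projective quotient.
\item\label{item:chart} At a point over a crossing with meridians $T_\gamma,T_{\gamma'}$, the map $X_\nu\to\Mb$ has the form $(u,v)\mapsto(u^{\nu(\gamma)},v^{\nu(\gamma')})$. Over the other points of the boundary it has the form $(u,v)\mapsto(u^{\nu(\gamma)},v)$.
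\item\label{item:fixed} Every power of $c_s$ which is non-trivial in $G_\nu$ has exactly one fixed point in $X_\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
The finite cover $\T/p^{-1}(M)\to\M$ extends to a finite map from a normal projective surface to $\Mb$. Over a crossing, this surface is the quotient of the chart in \ref{item:chart} by the finite group
\[\left(p^{-1}(M)\cap\langle T_\gamma,T_{\gamma'}\rangle\right)/\langle T_\gamma^{\nu(\gamma)},T_{\gamma'}^{\nu(\gamma')}\rangle,\]
and similarly over the other boundary points. As $\nu$ is $M$-invariant, these charts define a compact complex orbifold. Its fundamental group is $G_\nu$ by van Kampen's theorem.

By Theorem~\ref{thm:ball}, each chart is obtained from a small ball in $\Ball$ by taking cyclic branched covers along at most two orthogonal mirrors. Such a cover has curvature at most $-1$ by Gromov's branched covering lemma, see \cite[4.4]{Gro} and \cite[Section 3]{All}. A compact orbifold of curvature at most $-1$ is developable, with CAT$(-1)$ universal cover \cite[Theorem III.$\mathcal G$.2.15]{BH}. This cover contains $\T/K_\nu$ as the complement of a divisor, so it is $X_\nu$. The first two items follow.

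For the third, write $c_s=T_\gamma T_{\gamma'}^{-1}$, where $\gamma,\gamma'$ are disjoint curves of slope $s$. In the corresponding chart $c_s$ acts as $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$, where $\zeta$ is a primitive $\nu(s)$-th root of unity. So every non-trivial power has an isolated fixed point, and fixed sets in $X_\nu$ are convex.
\end{proof}

\begin{rem}[Comparison to cusped spaces]
Proposition~\ref{prop:space} plays the role of the uniformity theorem of \cite{MS}. There, the directions corresponding to Dehn twists are replaced by horoballs, and the resulting spaces are uniformly hierarchically hyperbolic. We need uniform Gromov hyperbolicity and varying orders, so we replace these directions by cones of bounded radius. The price is that residual finiteness of $G$ no longer produces a large injectivity radius. Proposition~\ref{prop:collar} makes up for this.
\end{rem}

\subsection{The fibre subgroup}

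\begin{lem}\label{lem:fibre}
The kernel of $F\to F_\nu$ is the normal closure $J$ of all the $x_i^5$ and $c_s^{\nu(s)}$. Moreover, $G_\nu/F_\nu$ is a cocompact Fuchsian group.
\end{lem}

\begin{proof}
The group $G_\nu/F_\nu=M/p(K_\nu)$ is the fundamental group of a closed $2$-orbifold. The latter is a branched cover of the sphere with three cone points of order five, and is therefore hyperbolic. It follows that $p(K_\nu)$ is the fundamental group of a plane minus a closed discrete set, whose points correspond to $p(K_\nu)$-orbits of slopes. So $p(K_\nu)$ is free on the elements $\tau_s^{\nu(s)}$, where $s$ ranges over a suitable set $\Sl_0$ of orbit representatives.

Clearly $J\le K_\nu$, and $J$ is normal in $p^{-1}(M)$. By Lemma~\ref{lem:twists}, all the $T_\gamma^{\nu(\gamma)}$ of slope $s$ have the same image $u_s$ in $K_\nu/J$. These elements generate $K_\nu/J$, and $gu_sg^{-1}=u_{p(g)s}$. The subgroup generated by $\{u_s\}_{s\in\Sl_0}$ maps isomorphically onto $p(K_\nu)$, and by the conjugation formula it contains every $u_s$. Hence $K_\nu/J\to p(K_\nu)$ is injective, that is, $K_\nu\cap F=J$.
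\end{proof}

\subsection{Short elements}

\begin{lem}\label{lem:short}
There is a set $\Sigma\subset G$, which is the union of a finite set and finitely many subgroups $\langle T_\gamma\rangle$, with the following property. For every $R$ there is $\ell$ such that, for every weight $\nu$, each $g\in G_\nu$ with $\dist(o,go)\le R$ is the image of a product of $\ell$ elements of $\Sigma$.
\end{lem}

\begin{proof}
Cover $\Mb$ by the open vertex stars $O_i$ of a triangulation, so fine that each $O_i$ lies in a coordinate polydisc $O_i'$ meeting the boundary in a union of axes. Each non-empty set $O_i\cap O_j\cap\M$ is connected, and we mark a point in it. We also mark the image of $o$, and join it to the other marked points by fixed paths in $\M$.

Some preimage of $g$ is represented by a loop in $\M$ of length at most $R+1$. By the Lebesgue number lemma, this loop can be cut into a number of arcs bounded in terms of $R$, each lying in some $O_i$. Slide each cut point to the marked point of the corresponding intersection. Every arc now joins two marked points inside some $O_i'\cap\M$. Up to homotopy, it is a loop in $O_i'\cap\M$ followed by one of finitely many fixed paths. Such a loop is a product of powers of at most two meridians.
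\end{proof}

\section{Killing torsion}\label{sec:killing}

This section turns certain subgroups of the fibre into peripheral subgroups of projective groups. We first specify which subgroups are allowed.

\begin{defn}\label{def:seed}
Let $\Sl$ be a finite set of slopes and let $n$ be a function from $\Sl$ to the positive multiples of $5$. The pair $(\Sl,n)$ is a \emph{seed} if the group
\[Q(\Sl,n)=F/\ncl{x_1^5,\dots,x_4^5,\ c_s^{n(s)}\ (s\in\Sl)}\]
is hyperbolic and virtually special, and $c_s$ has order exactly $n(s)$ in it for every $s\in\Sl$. An element of $Q(\Sl,n)$ is \emph{nodal} if it is conjugate to a power of $c_s$ for some $s\in\Sl$.

A weight $\nu$ is \emph{adapted} to the seed if $\nu|_\Sl=n$, in which case $Q(\Sl,n)$ maps onto $F_\nu$. A finitely generated subgroup $H\le Q(\Sl,n)$ is \emph{uniformly undistorted} if there is $\kappa$ such that, for every adapted $\nu$, the map $H\to G_\nu$ is injective and $h\mapsto ho$ is a $(\kappa,\kappa)$-quasi-isometric embedding into $X_\nu$. Here and below, $H$ carries a fixed word metric.
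\end{defn}

\begin{thm}\label{thm:main}
Let $(\Sl,n)$ be a seed, and let $H\le Q(\Sl,n)$ be a uniformly undistorted subgroup whose torsion elements are all nodal. Let $L\unlhd H$ be generated by torsion elements. Then there are an adapted weight $\nu$ and a finite-index subgroup $\Gamma\le G_\nu$ containing $H$ such that, if $N$ is the normal closure of $L$ in $\Gamma$, the following hold.
\begin{enumerate}
\item $H\cap N=L$, and $\Gamma/N$ is hyperbolic relative to $H/L$.
\item $\Gamma/N$ is the fundamental group of a smooth projective surface, whose universal cover has a proper surjective holomorphic map to $X_\nu/N$.
\end{enumerate}
\end{thm}

\noindent The proof takes three independent propositions, one in each of the next subsections.

\subsection{Wide collars}

\begin{prop}\label{prop:collar}
Let $(\Sl,n)$ be a seed and let $H\le Q(\Sl,n)$ be uniformly undistorted. For every $R$ there are an adapted weight $\nu$ and a finite-index subgroup $\Gamma\le G_\nu$ containing $H$, such that every $g\in\Gamma$ with $\dist(o,go)\le R$ belongs to $H$.
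\end{prop}

\begin{proof}
We first note that any slope $s$ can be added to a seed. Indeed, Lemma~\ref{lem:msqt} gives a multiple $k$ of $5$ such that killing $c_s^k$ preserves hyperbolicity, virtual specialness, and the orders of the slopes already in the seed. Define $n(s)$ as the order of $c_s$ in this quotient. It is a multiple of $5$ because the quotient maps onto $H_1(F;\Z/5)$.

The \emph{twist group} of a seed $(\Sl',n')$ is the subgroup of $G$ generated by the fifth powers of the horizontal twists and by all $T_\gamma^{n'(s)}$, where $\gamma$ has slope $s\in\Sl'$. Let $\Sigma$ and $\ell$ be given by Lemma~\ref{lem:short}.

\begin{claim}\label{claim:finite}
There are a seed $(\Sl',n')$ extending $(\Sl,n)$, with twist group $K'$, and a finite set $\Phi\subset G$, such that $\Sigma^\ell\subseteq K'\Phi$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:finite}]
We use induction on $\ell$, the case $\ell=0$ being trivial. Suppose that $\Sigma^\ell\subseteq K'\Phi$. Consider the finitely many curves $e\gamma$, where $e\in\Phi$ and $\gamma$ is one of the curves defining $\Sigma$. Add the slopes of the non-horizontal ones to the seed, and let $K''$ be the new twist group. Since $eT_\gamma^j=T_{e\gamma}^je$ and $K''$ contains a positive power of $T_{e\gamma}$, the set $\Phi\Sigma$ lies in finitely many right cosets of $K''$. So does $\Sigma^{\ell+1}$.
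\end{proof}

\noindent Set $Q'=Q(\Sl',n')$. The subgroup $p(K')=\langle\tau_s^{n'(s)}\rangle_{s\in\Sl'}$ of the free group $\Lambda$ is finitely generated. By M.~Hall's theorem it lies in a finite-index subgroup $M'$ such that
\begin{equation}\label{eq:hall}
M'\cap p(\Phi)\subseteq p(K').
\end{equation}
Call a finite quotient $\phi\colon Q'\to A$ \emph{good} if it is injective on $\langle c_s\rangle$ for all $s\in\Sl'$, and the map $Q'\to H_1(F;\Z/5)$ factors through it. Good quotients exist, as $Q'$ is residually finite. Given one, let $F_0$ be the kernel of $F\to A$, let $N_G(F_0)$ be its normaliser, and set
\[M=M'\cap p(N_G(F_0)),\qquad \nu(s)=\min\{k>0\mid c_s^k\in F_0\text{ and }\tau_s^k\in M'\}.\]

\begin{claim}\label{claim:weight}
These define a weight adapted to $(\Sl',n')$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:weight}]
The subgroup $M$ has finite index, since $F$ has finitely many subgroups of each finite index. The group $p^{-1}(M)$ normalises $F_0$ and $M$ normalises $M'$, so $\nu$ is $M$-invariant. If $\gamma$ has slope $s$ then $T_\gamma^{\nu(s)}$ normalises $F_0$ by Lemma~\ref{lem:twists}, so $\tau_s^{\nu(s)}\in M$. Finally, goodness ensures that $5$ divides $\nu(s)$ and that $\nu=n'$ on $\Sl'$.
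\end{proof}

\noindent In particular, the composition $H\to Q'\to X_\nu$ is a quasi-isometric embedding for at least one weight, and $H$ injects into $Q'$. The second map is Lipschitz, so $H$ is quasiconvex in $Q'$, hence separable.

For each $e\in\Phi$ with $p(e)\in p(K')$, choose an element of $F\cap K'e$, and let $f_e$ be its image in $Q'$. By separability we can choose the good quotient $\phi$ so that
\begin{equation}\label{eq:sep}
\phi(f_e)\in\phi(H)\ \Longrightarrow\ f_e\in H.
\end{equation}
Let $\nu$ be the corresponding weight. By Lemma~\ref{lem:fibre}, the quotient of $G_\nu$ by the image of $F_0$ has $A$ as a normal subgroup, with cocompact Fuchsian quotient. Such a group is residually finite, because a central extension of a closed surface group by a finite group splits over a finite-index subgroup. Hence there is a finite quotient $\psi$ of $G_\nu$ whose restriction to $F_\nu$ has the same kernel as $F_\nu\to A$. Put $\Gamma=\psi^{-1}(\psi(H))$.

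Let $g\in\Gamma$ satisfy $\dist(o,go)\le R$. Since $K'\le K_\nu$, Lemma~\ref{lem:short} and Claim~\ref{claim:finite} show that $g$ is the image of some $e\in\Phi\cap p^{-1}(M)$. By \eqref{eq:hall} we have $p(e)\in p(K')$, so $g$ is the image of $f_e$. Now $\psi(g)\in\psi(H)$ gives $\phi(f_e)\in\phi(H)$, and $g\in H$ by \eqref{eq:sep}.
\end{proof}

\noindent Taking $H$ to be trivial shows that every seed has an adapted weight.

\subsection{Filling inside a collar}
In the usual Dehn filling theorem the filling kernel must avoid a finite set. A wide collar removes this restriction.

\begin{prop}\label{prop:sparse}
Let $H$ be a finitely generated group, $L\unlhd H$, and $\kappa\ge1$. There is $R$ with the following property. Let a group $\Gamma\ge H$ act properly and cocompactly on a proper CAT$(-1)$ space $X$, with a base point $o$, and suppose that:
\begin{enumerate}[label=(\alph*)]
\item $h\mapsto ho$ is a $(\kappa,\kappa)$-quasi-isometric embedding of $H$;
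\item every non-trivial torsion element of $L$ has exactly one fixed point;
\item every $g\in\Gamma$ with $\dist(o,go)\le R$ lies in $H$.
\end{enumerate}
Let $N$ be the normal closure of $L$ in $\Gamma$. Then $H\cap N=L$, and $\Gamma/N$ is hyperbolic relative to $H/L$.
\end{prop}

\begin{proof}
We may assume that $H$ is hyperbolic and $\Gamma\ne H$. A constant is called \emph{uniform} if it depends only on $H$ and $\kappa$. The orbit $Ho$ is $C$-quasiconvex for a uniform $C$.

\begin{claim}\label{claim:displacement}
There is a uniform $D$ such that $\dist(x,Ho)\le D\,\dist(x,hx)+D$ for all $x\in X$ and $h\in L-\{1\}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:displacement}]
Suppose that $h$ has finite order $j$, and let $v$ be its fixed point. Then $v$ is the circumcentre of every $\langle h\rangle$-orbit, so $\dist(x,v)\le j\,\dist(x,hx)$ for all $x$. There are finitely many conjugacy classes of torsion elements in $H$. Hence $j$ is uniformly bounded, and $h$ moves some point of $Ho$ a uniformly bounded amount. Applying the inequality to that point bounds $\dist(v,Ho)$.

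Suppose that $h$ has infinite order. Its axis is a limit of geodesics with endpoints in $Ho$, so it lies within distance $C$ of $Ho$. The stable word lengths of infinite-order elements of $H$ are bounded away from zero. Thus a uniform power $h^j$ translates the axis by at least $100$. The geodesic from $x$ to $h^jx$ then passes within a universal distance of the axis, and its length is at most $j\,\dist(x,hx)$.
\end{proof}

\noindent Let $Z$ be the closed $r$-neighbourhood of $Ho$, where $r\ge2\kappa$. It is connected, and it is $C$-quasiconvex by convexity of the metric. By (c), its translates $gZ$, for $gH\in\Gamma/H$, are pairwise at distance at least $R-2r$. Assuming $R-2r\ge1$, let $\hat X$ be the length space obtained by collapsing each translate to a point, called an apex. It is geodesic, because the translates form a locally finite family and the distances between them form a closed discrete set. A path of length $t$ meets at most $t+1$ apices, so $\hat X$ is uniformly quasi-isometric to the space obtained by coning off the translates. By \cite[Proposition 2.6]{KR}, it is $\delta$-hyperbolic for a uniform $\delta\ge1$ which does not depend on $r$ or $R$. We now set
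\[\bar\delta=\varkappa\delta,\qquad r=\max\{2\kappa,\,100D\delta+D\},\qquad R=2r+1000\bar\delta.\]
By Claim~\ref{claim:displacement},
\begin{equation}\label{eq:move}
\dist(x,hx)>100\delta\quad\text{for all }x\in X-Z\text{ and }h\in L-\{1\}.
\end{equation}

\begin{claim}\label{claim:rotating}
The conjugates of $L$ form a very rotating family on $\hat X$, and $H\cap N=L$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:rotating}]
Let $c$ be the apex coming from $Z$, whose stabiliser is $H$. Take $h\in L-\{1\}$ and points $x,y$ as in the very rotating condition. A geodesic from $hx$ to $y$ meets no apex, so $\dist_X(hx,y)\le15\delta$. If a geodesic from $x$ to $y$ missed $c$, it would miss all apices, giving $\dist_X(x,y)\le80\delta$. This contradicts \eqref{eq:move}.

A non-trivial element $g\in H\cap N$ fixes $c$. By Theorem~\ref{thm:DGO} it belongs to the rotation group of some apex $c'$. If $c'\ne c$, consider the point at distance $30\delta$ from $c'$ on a geodesic from $c'$ to $c$. It is moved at most $4\delta$ by $g$ in $\hat X$, hence also in $X$, against \eqref{eq:move}. So $c'=c$ and $g\in L$.
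\end{proof}

\noindent The group $E=\Gamma/N$ acts properly and cocompactly on $V=X/N$. The space $\hat V=\hat X/N$ is obtained from $V$ by collapsing the images of the translates of $Z$, and it is $\bar\delta$-hyperbolic by Theorem~\ref{thm:DGO}. Its apices are $1000\bar\delta$-separated and form a single orbit, with stabiliser $H/L$.

Consider the set of points of $\hat V$ at distance at least $100\bar\delta$ from all apices, and choose a $1$-dense subset $\mathcal N$ of it consisting of finitely many $E$-orbits. Let $\mathcal K$ be the graph whose vertices are the apices and the points of $\mathcal N$. Two points of $\mathcal N$ are adjacent if they are at distance at most $3$, and an apex is adjacent to the points of $\mathcal N$ within distance $100\bar\delta+1$. Then $\mathcal K$ is connected and quasi-isometric to $\hat V$, hence hyperbolic. Vertices in $\mathcal N$ have finite valence and finite stabilisers, so edge stabilisers are finite and there are finitely many orbits of edges. By Bowditch's definition of relative hyperbolicity \cite{Bow}, it remains to prove the following.

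\begin{claim}\label{claim:fine}
Each edge of $\mathcal K$ lies in finitely many circuits of any given length.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:fine}]
Only apices can have infinite valence, and $\mathcal N$ is locally finite in $V$. It therefore suffices to bound $\dist_V(x,y)$ in terms of $t$, whenever $x,y$ are neighbours of an apex $c$ which are joined by a path of length $t$ in $\mathcal K-\{c\}$. Replacing edges by geodesics gives a path in $\hat V$ of length at most $101\bar\delta t$, which stays at distance at least $90\bar\delta$ from $c$. Subdivide it into steps of length at most one, join each subdivision point to $c$ by a geodesic, and mark the point of this geodesic at distance $50\bar\delta$ from $c$. By hyperbolicity, consecutive marked points are at distance at most $10\bar\delta$. Geodesics between them meet no apex, so the same bound holds in $V$. Finally, $x$ and $y$ are within distance $51\bar\delta$ in $V$ of the first and last marked points.
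\end{proof}
\noindent This finishes the proof of Proposition~\ref{prop:sparse}.
\end{proof}

\subsection{From orbifolds to smooth surfaces}
The next statement is a version of a construction going back to Serre and Koll\'ar \cite{Kol}; compare \cite[Section 2.3]{BK}. We include a proof since our actions may have curves of fixed points.

\begin{prop}\label{prop:realise}
Let $V$ be a simply connected complex surface with quotient singularities. Let a group $E$ act on $V$ faithfully, properly, and holomorphically, with projective quotient. Then there are a smooth projective surface $Y$ with $\pi_1(Y)\cong E$ and a proper surjective holomorphic map $\widetilde Y\to V$.
\end{prop}

\begin{proof}
The action lifts to the minimal resolution $V'$, which is simply connected because its exceptional fibres are trees of rational curves. Let $\mathbb P\to V'$ be the projectivisation of the bundle $(TV'\oplus\mathcal O)^{\oplus3}$. This is a simply connected manifold of dimension ten on which $E$ acts properly. It carries an $E$-equivariant line bundle which is ample relative to $V$. A power of this bundle descends to $\mathbb P/E$ and is ample relative to $V/E$, so $\mathbb P/E$ is projective.

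If a non-trivial element fixes $y\in V'$, then it has finite order and acts non-trivially on $T_yV'$. Its eigenspaces in $(T_yV'\oplus\C)^{\oplus3}$ thus have codimension at least three. So the points of $\mathbb P$ with non-trivial stabiliser form an analytic subset of dimension at most seven. Its complement is simply connected, and projects to a smooth quasi-projective variety $\mathcal U\subseteq\mathbb P/E$ with fundamental group $E$.

Let $Y$ be the intersection of $\mathbb P/E$ with eight general hyperplanes. It is a smooth projective surface contained in $\mathcal U$, and $\pi_1(Y)\to\pi_1(\mathcal U)$ is an isomorphism by the Lefschetz theorem for quasi-projective varieties \cite[Part II, 1.2]{GM}. The preimage of $Y$ in $\mathbb P$ is therefore $\widetilde Y$, and it maps properly to $V$. This map is onto because $Y$ meets every fibre of $\mathbb P/E\to V/E$, as these have dimension at least eight.
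\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa$ be as in Definition~\ref{def:seed}, and let $R$ be given by Proposition~\ref{prop:sparse}. Note that $R$ does not depend on any weight. Now choose $\nu$ and $\Gamma$ by Proposition~\ref{prop:collar}. Hypothesis (b) of Proposition~\ref{prop:sparse} holds by Proposition~\ref{prop:space}\ref{item:fixed}, so the first conclusion follows.

The group $N$ is generated by elements with fixed points in $X_\nu$, so $V=X_\nu/N$ is simply connected by Armstrong's theorem \cite{Arm}. The group $\Gamma/N$ acts on $V$ properly, and freely on a dense open subset. The quotient $X_\nu/\Gamma$ is finite over $X_\nu/G_\nu$, hence projective. Proposition~\ref{prop:realise} gives the second conclusion.
\end{proof}

\section{Failure of holomorphic convexity}\label{sec:shaf}

We now prove Theorem~\ref{thm:A}. Let $a$ be the slope with $c_a=x_1x_2$, and take $\Sl=\{a\}$ and $n(a)=10$. Then
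\[Q(\Sl,n)=\Delta_+*_{\langle c_a\rangle}\Delta_-,\]
where $\Delta_+=\langle x_1,x_2\rangle$ and $\Delta_-=\langle x_3,x_4\rangle$ are $(5,5,10)$ triangle groups. In particular $(\Sl,n)$ is a seed. We need deep subgroups of genus zero in the two factors.

\begin{lem}\label{lem:genuszero}
For every finite set $\Phi\subset\Delta_\pm-\{1\}$ there is a finite-index subgroup $H_\pm\le\Delta_\pm$, disjoint from $\Phi$, whose torsion elements are nodal and which has a presentation
\[\langle y_1,\dots,y_t\mid y_1^{m_1},\dots,y_t^{m_t},\ y_1\cdots y_t\rangle,\qquad m_i\in\{5,10\}.\]
\end{lem}

\begin{proof}
By symmetry we consider $\Delta_+$. Let $\Delta'$ be the kernel of the map to $\Z/5$ sending $x_1$ to $1$ and $x_2$ to $-1$. This is the group of a sphere with five cone points of order $10$, all lying over the cone point of $c_a$. Hence its torsion elements are nodal. Moreover, $\Delta'$ is isomorphic to the orientation-preserving subgroup of the reflection group of a hyperbolic pentagon $\Pi_0$ with all angles $\pi/10$.

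In the corresponding tiling, let $\Pi_{j+1}$ be the union of the tiles meeting $\Pi_j$. By induction, $\Pi_j$ is a convex polygon, and each vertex of the tiling on its boundary lies in one or two of its tiles. Indeed, the new tiles form a ring, in which each tile meets the previous polygon in a vertex or a side and shares one side with each of its two neighbours. So all angles of $\Pi_j$ equal $\pi/10$ or $\pi/5$. By Poincar\'e's theorem, $\Pi_j$ is a fundamental domain for the group generated by the reflections in its sides. The orientation-preserving subgroup of this group has the required presentation. Its non-trivial elements move the interior of $\Pi_j$ off itself, so it avoids $\Phi$ when $j$ is large.
\end{proof}

\noindent Let $\gamma_\pm$ be the two disjoint curves of slope $a$ stabilised by $\langle x_1,x_2\rangle$ and $\langle x_3,x_4\rangle$. For an adapted weight $\nu$, they determine a point $v\in X_\nu$ over a crossing of two lines. Let $D_\pm$ be the components of the preimages of these lines which pass through $v$.

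\begin{lem}\label{lem:freeproduct}
The subgroups $H_\pm$ can be chosen so that they generate a uniformly undistorted free product $H=H_+*H_-\le Q(\Sl,n)$. Moreover, $\Delta_\pm$ preserves $D_\pm$ and acts on it cocompactly.
\end{lem}

\begin{proof}
In each chart, $D_+$ is the fixed set of a rotation. It is therefore locally convex, hence convex and simply connected. The line below it contains three crossings, two with horizontal lines and one with the line below $D_-$. By Proposition~\ref{prop:space}\ref{item:chart}, $D_+$ is the universal cover of the orbifold structure with orders $5,5,10$ on this line. Pushing the line, minus its crossings, into a nearby fibre of $\lambda$ identifies its fundamental group with $\langle x_1,x_2\rangle\le F$. So $\Delta_+$ acts on $D_+$ as the deck group. In particular, the pointed metric space $(D_+,v)$ and the action of $\Delta_+$ on it do not depend on $\nu$. The same holds for $D_-$.

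There is a universal $\ell_0$ such that, in any CAT$(-1)$ space, a broken geodesic with segments of length at least $\ell_0$ and angles at least $\pi/2$ has endpoints at distance at least half its length. By Lemma~\ref{lem:genuszero} we can choose $H_\pm$, independently of $\nu$, so that their non-trivial elements move $v$ by at least $\ell_0$.

Let $h_1\cdots h_j$ be a reduced word in $H_+*H_-$, and consider the broken geodesic through $v$, $h_1v$, $h_1h_2v,\dots,h_1\cdots h_jv$. At each break point $gv$, one segment lies in $gD_+$ and the other in $gD_-$. The $1$-Lipschitz map $\beta$ sends short initial parts of these segments isometrically into orthogonal mirrors, so the angle between them is at least $\pi/2$. Hence
\[\tfrac12\sum_i\dist(v,h_iv)\le\dist(v,h_1\cdots h_jv)\le\sum_i\dist(v,h_iv).\]
The sum does not depend on $\nu$ and is comparable to word length. Finally, $\dist(o,v)$ is bounded by the length of a fixed path in $\T$.
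\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $H$ be as in Lemma~\ref{lem:freeproduct}. Its torsion elements are conjugate into the factors, so they are nodal. Let $L_\pm$ be the normal closure of $y_3,\dots,y_t$ in $H_\pm$, so that $H_\pm/L_\pm$ is cyclic of order $5$ or $10$. Let $L$ be the normal closure of $L_+\cup L_-$ in $H$. Then $H/L$ is a free product of two non-trivial finite groups, so it is infinite and hyperbolic.

Theorem~\ref{thm:main} gives a smooth projective surface $Y$ and a proper surjective holomorphic map $\pi\colon\widetilde Y\to V=X_\nu/N$. The group $\pi_1(Y)$ is hyperbolic relative to the hyperbolic group $H/L$, and is thus hyperbolic \cite{Osin06}.

Let $\mathcal D\subset V$ be the image of $H\cdot(D_+\cup D_-)$. It is connected, since $D_+$ meets $D_-$ and $H$ is generated by subgroups preserving them. It is a union of compact irreducible curves, since $L_\pm\le N$ acts cocompactly on $D_\pm$. Hence every holomorphic function on $V$ is constant on $\mathcal D$. Moreover $\mathcal D$ contains an orbit of the infinite group $H/L$, which acts properly on $V$. So $\pi^{-1}(\mathcal D)$ contains a sequence without accumulation points.

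Let $f$ be a holomorphic function on $\widetilde Y$. It descends to the Stein factorisation of $\pi$, which is a finite branched cover of the normal surface $V$. Taking symmetric functions of its values on the fibres shows that $f$ satisfies a monic polynomial whose coefficients are holomorphic on $V$. These coefficients are constant on $\mathcal D$, so $f$ takes finitely many values on $\pi^{-1}(\mathcal D)$. Thus $\widetilde Y$ is not holomorphically convex.
\end{proof}

\section{Prescribing peripheral subgroups}\label{sec:peripheral}

For $q\ge9$ and $m\ge2$, let
\[W=W(q,m)=\langle w_i\ (i\in\Z/q)\mid w_i^m,\ [w_i,w_{i+1}]\rangle,\]
and let $W_0$ be the kernel of the map $W\to\Z/m$ sending each $w_i$ to $1$. Given a $q$-gon $P$ with sides indexed by $\Z/q$, let $I$ be obtained from $W\times P$ by identifying $(w,x)$ with $(ww_i,x)$ whenever $x$ lies on the $i$-th side. This is Bourdon's building \cite{Bou}. It is simply connected, $W$ acts on it properly and cocompactly, and the elements with a fixed point are exactly the torsion elements. These are the conjugates of elements of the groups $\langle w_i,w_{i+1}\rangle$.

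Write $\Tor(H)$ for the subgroup generated by the torsion elements of a group $H$. This section proves the following two statements.

\begin{prop}\label{prop:building}
For every $m\ge2$ there are $q\ge10$ and a seed $(\Sl,n)$ such that $W_0$ embeds in $Q(\Sl,n)$ as a uniformly undistorted subgroup whose torsion elements are nodal.
\end{prop}

\begin{prop}\label{prop:telescope}
For every finitely presented group $B$ there is $m\ge2$ such that, for every $q\ge9$, the group $W_0$ has a finitely generated undistorted subgroup $H$ for which $H/\Tor(H)$ is the free product of $B$ and a free group of finite rank.
\end{prop}

\noindent We first deduce the remaining results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:C} and Corollary~\ref{cor:D}]
Choose $m$ by Proposition~\ref{prop:telescope}, then $q$ and the seed by Proposition~\ref{prop:building}, and then $H$. Theorem~\ref{thm:main}, with $L=\Tor(H)$, gives a smooth projective surface whose fundamental group $E$ is hyperbolic relative to the free product of $B$ and a free group. That free product is hyperbolic relative to $B$, and therefore so is $E$ \cite[Corollary 1.14]{DS}. Peripheral subgroups are undistorted and almost malnormal, and if $B$ is hyperbolic then so is $E$ \cite{Osin06}.
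\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The group $B'=B*\Z$ has Dehn function $\overline{\delta_B}$ by \cite{GS}. Apply Theorem~\ref{thm:C} to $B'$, and let $E$ be the resulting group. Relative hyperbolicity gives $\delta_{B'}\preceq\delta_E$ by \cite[Section 4.3]{DGO}, and $\delta_E\preceq\overline{\delta_{B'}}$ by \cite[Chapter 2]{Osin06}. Both bounds are equivalent to $\overline{\delta_B}$.
\end{proof}

\subsection{A totally real polygon}
The antiholomorphic involution $\sigma(\lambda,z)=(\bar\lambda,\bar\lambda/\bar z)$ is complex conjugation followed by a relabelling of the five points. It thus extends to the orbifold of Theorem~\ref{thm:ball}, lifts to $\Ball$, and is an isometry. Its fixed set contains the punctured disc
\[P^\circ=\{(|z|^2,z)\mid 0<|z|<1\}\subset\M.\]
We describe how $P^\circ$ approaches the boundary of $\Mb$.
\begin{itemize}
\item At the crossing over $\lambda=0$, use the coordinates $(\xi,\eta)=(z,\lambda/z)$. Then $\sigma(\xi,\eta)=(\bar\eta,\bar\xi)$, and the closure of $P^\circ$ is the plane $\{\eta=\bar\xi\}$. This adds a \emph{centre} to $P^\circ$.
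\item Near $\lambda=1$, write $\lambda=1-\varepsilon$ and $z=\sqrt\lambda\,e^{it}$. Then $\sigma(\varepsilon,t)=(\bar\varepsilon,\bar t)$ and $P^\circ=\{\varepsilon>0,\ t\in\mathbb R/2\pi\Z\}$, and $\Mb$ is the blowup at $\varepsilon=t=0$. The horizontal lines $z=1$ and $z=\lambda$ meet the exceptional line at $t/\varepsilon=\mp i/2$, away from the closure of $P^\circ$. In the chart $(\varepsilon,t)$ with $t\ne0$, and in the chart $(\varepsilon,t/\varepsilon)$, the set $P^\circ$ is a real half-plane. This adds two \emph{sides}. In the chart $(t,\varepsilon/t)$ at the crossing, it consists of two opposite real quadrants. This adds two \emph{corners}.
\end{itemize}
So $P^\circ$ completes to a bigon with a marked centre.

Fix a component $\widetilde P\subset\T$ of the preimage of $P^\circ$. It lies over a lift of the interval $0<\lambda<1$, whose ends determine slopes $b$ (at $0$) and $a$ (at $1$). The stabiliser of $\widetilde P$ is generated by the class $c_b\in F$ of a circle $|z|=\sqrt\lambda$. The sides of $\widetilde P$ are indexed by $\Z$, and the meridian around the $i$-th side is a twist $T_i$ around a curve of slope $a$. The curves of $T_i$ and $T_{i+1}$ are distinct and disjoint, and we can choose the indexing so that $c_bT_ic_b^{-1}=T_{i+2}$.

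\subsection{Embedding the building}

\begin{proof}[Proof of Proposition~\ref{prop:building}]
The group $Q_0=F/\ncl{x_1^5,\dots,x_4^5,c_a^{5m}}$ is an amalgam of two triangle groups over a finite group, so it is hyperbolic and virtually special. Let $b_j=\tau_a^{5j}b$ for $0\le j<m$. By Lemma~\ref{lem:twists}, $T_0^5$ induces an automorphism of $Q_0$ of order dividing $m$, which cyclically permutes the conjugacy classes of the subgroups $\langle c_{b_j}\rangle$. By Lemma~\ref{lem:msqt} there is a multiple $k$ of $5$ such that
\[Q=Q_0/\ncl{c_{b_0}^k,\dots,c_{b_{m-1}}^k}\]
is hyperbolic and virtually special, and $c_a$ has order $5m$ in it. The automorphism descends to $Q$, so all the $c_{b_j}$ have the same order there. This order is a multiple of $5$, and we may assume that it equals $k$. We obtain a seed with $\Sl=\{a,b_0,\dots,b_{m-1}\}$, $n(a)=5m$, and $n(b_j)=k$. Set $q=2k\ge10$.

Let $G_1=p^{-1}\langle\tau_a^5\rangle$, and let $K_1$ be generated by $T_0^{5m}$ and the kernel of $F\to Q$. By Lemma~\ref{lem:twists}, $K_1$ is normal in $G_1$, contains every $T_i^{5m}$, and has quotient $G_1/K_1=Q\rtimes\Z/m$. Since $T_{i+q}=c_b^kT_ic_b^{-k}$, there is a homomorphism
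\[\theta\colon W\to G_1/K_1,\qquad\theta(w_i)=T_i^5,\]
which maps $W_0$ into $Q$. A torsion element of $W_0$ is conjugate in $W$ to a power of some $w_iw_{i+1}^{-1}$. Its image is a power of $T_\gamma T_{\gamma'}^{-1}$ for two disjoint curves of slope $a$, and is therefore nodal.

As the polygon $P$ in the definition of $I$ we take the completion of $\widetilde P/\langle c_b^k\rangle$. This is the $k$-fold cover of the bigon, branched at the centre. We give $I$ the resulting length metric, which is geodesic and does not involve any weight.

Now let $\nu$ be an adapted weight. Then $K_1\le K_\nu$. Also, $\nu$ is $\tau_a^{5m}$-invariant, so it equals $k$ on the whole orbit $\langle\tau_a^5\rangle b$. Consider the map
\[W\times\widetilde P/\langle c_b^k\rangle\to\T/K_1\to\T/K_\nu,\qquad(w,x)\mapsto\theta(w)x.\]
It extends continuously to $W\times P\to X_\nu$. The polygons indexed by $w$ and $ww_i$ differ by five turns around their $i$-th side, so the extensions agree on that side. We get a $W_0$-equivariant map $\iota\colon I\to X_\nu$, which preserves the lengths of paths in each polygon.

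\begin{claim}\label{claim:local}
Every point of $I$ has a neighbourhood which $\iota$ maps homeomorphically onto a convex subset of $X_\nu$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:local}]
Near an interior point of a polygon, other than the centre, the image is the fixed set of a local lift of $\sigma$, and so is convex. At a centre we have a chart with $(\xi,\eta)=(u^k,v^k)$, and a neighbourhood is mapped homeomorphically onto $\{v=\zeta\bar u\}$ for some $k$-th root of unity $\zeta$. This is the fixed set of the lift $(u,v)\mapsto(\zeta\bar v,\zeta\bar u)$ of $\sigma$, so it is convex as well.

Consider a corner. Choose coordinates $(z_1,z_2)$ on $\Ball$ in which its image is the origin and the two mirrors are the axes. Some lift of $\sigma$ fixes the image of one of the polygons pointwise near the origin, and preserves each mirror. After rotating the coordinates, this lift is complex conjugation, and the polygon maps locally onto the quadrant $\{z_1,z_2\ge0\}$. We may write $\beta(u,v)=(u^m,v^m)$. The $m^2$ polygons at the corner differ by the $m^2$ deck transformations of this map. So a neighbourhood of the corner is mapped homeomorphically onto the full preimage of the quadrant in a small ball.

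To see that this set is convex, it suffices to retract the ball onto it without increasing lengths. Define $\rho(u)=\zeta\max\{\re u^m,0\}^{1/m}$, where $\zeta$ is an $m$-th root of unity whose argument is closest to that of $u$. This function is continuous, as it vanishes wherever $\zeta$ is ambiguous. The retraction $(u,v)\mapsto(\rho(u),\rho(v))$ covers the map
\[(z_1,z_2)\mapsto(\max\{\re z_1,0\},\max\{\re z_2,0\}),\]
so we must check that the latter is $1$-Lipschitz. For $\alpha\in\mathbb R^2$, the covector $\re(\alpha\cdot dz)$ at $z\in\Ball$ has squared norm
\[(1-|z|^2)(|\alpha|^2-|\alpha\cdot z|^2).\]
This does not decrease when $z$ is replaced by $\re z$. Hence $z\mapsto\re z$ is $1$-Lipschitz onto $\Ball\cap\mathbb R^2$, which is the Klein model of the hyperbolic plane. There, replacing a coordinate by its positive part is the closest point projection to a half-plane, and is also $1$-Lipschitz.

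For an interior point of a side, the same argument applies with the retraction $(u,z_2)\mapsto(\rho(u),\re z_2)$.
\end{proof}

\noindent By Claim~\ref{claim:local}, $\iota$ sends geodesics to local geodesics, which are geodesics because $X_\nu$ is CAT$(-1)$. So $\iota$ is an isometric embedding. The group $W_0$ acts faithfully, properly, and cocompactly on $I$, and the distance from $o$ to the image of the base polygon is at most $\dist_\T(o,\widetilde P)$. Therefore $W_0\to G_\nu$ is injective, and its orbit map is a quasi-isometric embedding with constants independent of $\nu$. As adapted weights exist, $\theta$ is injective on $W_0$.
\end{proof}

\subsection{Subgroups of the building lattice}
It remains to choose $H$. The retraction used below is an instance of the canonical completion and retraction of Haglund and Wise \cite{HW}.

\begin{proof}[Proof of Proposition~\ref{prop:telescope}]
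Let $\Xi$ be the barycentric subdivision of a finite connected simplicial $2$-complex with fundamental group $B$. It is a flag complex whose vertices are $3$-coloured. For $m$ large, we can thus regard it as a subcomplex of the join $\Z/m*\Z/m*\Z/m$, whose set of triangles is $\Omega=(\Z/m)^3$.

Split $\Z/q$ into three arcs $A_1,A_2,A_3$, each consisting of at least three consecutive indices, and choose $i_j\in A_j$ which is not an endpoint. Let $W$ act on the right on $\Omega$ as follows. For $i\in A_j$, the generator $w_i$ adds $1$ to the $j$-th coordinate, with one exception: $w_{i_j}$ fixes a triangle if the edge opposite to its $j$-th vertex does not belong to $\Xi$. This condition does not involve the $j$-th coordinate. So each generator acts with order dividing $m$, and consecutive generators commute. The action is transitive. Let $U$ be the stabiliser of a triangle $\omega_0$.

\begin{claim}\label{claim:quotient}
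$U/\Tor(U)$ is the free product of $B$ and a free group of finite rank.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:quotient}]
By Armstrong's theorem \cite{Arm}, $U/\Tor(U)=\pi_1(U\backslash I)$. The complex $U\backslash I$ has one polygon for each $\omega\in\Omega$. Identify this polygon with the triangle $\omega$, so that the sides in $A_j$ form the edge opposite to the $j$-th vertex. The triangles are then glued as in the join, except that along each edge not in $\Xi$ an open middle segment is left unglued. As $\Xi$ is flag, every triangle not in $\Xi$ has such a free segment, and can be collapsed from it. What remains is a finite connected complex, obtained from $\Xi$ by adding vertices and edges.
\end{proof}

\noindent Write $u\in U$ as a positive word in the generators. Read this word starting from $\omega_0$, delete every letter which fixes the current triangle, and call the result $\varrho(u)$. This is compatible with the relations. Indeed, either all or none of the letters of a subword $w_i^m$ are deleted, and the fixed set of $w_i$ is invariant under $w_{i\pm1}$. So $\varrho$ is an idempotent endomorphism of $U$. Its image $H$ is a retract of a finite-index subgroup of $W$, hence finitely generated and undistorted. Each surviving letter adds $1$ to the sum of the coordinates, so the number of surviving letters is a multiple of $m$. Thus $H\le W_0$.

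Deleting one letter multiplies $u$ by a conjugate of some $w_i^{-1}$ which lies in $U$. Hence $\varrho(u)\equiv u$ modulo $\Tor(U)$, and $H\to U/\Tor(U)$ is onto. Its kernel is $H\cap\Tor(U)$, which contains $\Tor(H)$ and is contained in $\varrho(\Tor(U))\le\Tor(H)$. So $H/\Tor(H)\cong U/\Tor(U)$, and we conclude by Claim~\ref{claim:quotient}.
\end{proof}

\end{document}
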